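# Inequivalent representations and certificates of non-representability over all finite fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix a finite field $F$ of order $q$ and characteristic $p$. Let $\nu(M)$ be the number of $F$-representations of a matroid $M$, up to row operations and column scaling. Write $\lambda(X)=r(X)+r(E-X)-r(M)$ for the *order* of $X\subseteq E=E(M)$.

**Previous results.** For 3-connected matroids, $\nu$ is bounded when $q\le5$ and unbounded when $q>5$ [8, 11]. Geelen and Whittle [6] bounded $\nu$ for 4-connected matroids over prime fields. Over other fields their theorem requires an excluded free spike. They deduced that non-representability over a prime field can be certified by $O(n^2)$ rank values [7].

Over non-prime fields no fixed connectivity suffices: when $q\ge m^m$, there are vertically $(m+1)$-connected matroids with arbitrarily many representations [3]. Kim, de Mesmay and Miltzow [9] note that no polynomial certificate has been published for general finite fields.

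We treat both problems over every finite field. An *$(\ell,b)$-chain of order $k$* is a sequence $\emptyset=X_0\subset X_1\subset\dots\subset X_\ell\subseteq E$ with $\lambda(X_i)\le k$ and $|X_i-X_{i-1}|\ge b$ for all $i$.

**Theorem 1.** There are constants $k$ and $c$, depending only on $F$, such that for all $\ell,b\ge1$, every 3-connected matroid $M$ with no $(\ell,b)$-chain of order $k$ satisfies
$$\nu(M)\le c^{\,4^\ell b}.$$

Thus long chains of low-order separations are the only source of many representations. Separations with two arbitrarily large sides are allowed.

**Corollary 2.** Vertically $(k+2)$-connected matroids have boundedly many inequivalent $F$-representations. For each $s$, so do the 3-connected matroids obtained by removing at most $s$ elements from an excluded minor for $F$-representability.

**Theorem 3.** If an $n$-element matroid is not $F$-representable, this can be certified by $n^{O(1)}$ rank values, where the exponent depends only on $F$.

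Geelen, Gerards and Whittle [4] have announced a proof of Rota's conjecture, which would give certificates of constant size. That project includes a bound on $\nu$ for highly connected matroids, announced with Huynh and van Zwam. To my knowledge these proofs have not appeared, and we use neither result. We do not prove Rota's conjecture, and for prime fields we do not recover the connectivity 4 of [6] or the exponent 2 of [7].

The proof has two main parts. Only boundedly many representations can be distinguished at the boundary of a planar grid (Section 4). On the other hand, differences between representations can be moved to such a boundary, unless they lie behind a low-order separation (Sections 3, 5 and 6).

## 2. Preliminaries

Constants may depend on $q$. To *remove* an element is to delete or contract it. Put $\kappa(S,T)=\min\{\lambda(X):S\subseteq X\subseteq E-T\}$. We use these standard facts [10].

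- $\lambda$ is symmetric and submodular and does not increase in minors. Removing one element lowers the order of a separation by at most one.
- (Tutte's linking theorem.) Some minor on $S\cup T$ has $\lambda(S)=\kappa(S,T)$.
- By removing elements of $X$, one can reduce $X$ to $\lambda(X)$ elements without changing its order.
- (Bixby–Coullard.) $\lambda_{M\setminus e}(X)+\lambda_{M/e}(Y)\ge\lambda(X\cap Y)+\lambda(X\cup Y\cup e)-1$.

A connected matroid is *nearly 3-connected* if every 2-separation has a side that is a series set or a parallel set. Bixby's lemma says that if $M$ is 3-connected, then $M\setminus e$ or $M/e$ is nearly 3-connected. Three applications of submodularity give
$$\lambda(X\cap A)+\lambda(X-A)\le\lambda(X)+2\lambda(A).\tag{1}$$

**Representations.** We identify a representation with the null space $C\le F^E$ of its matrix. Equivalence is then rescaling of coordinates. We write $C|Y$ for the subspace of vectors supported on $Y$, and $C.Y$ for the projection to $Y$. These represent the deletion and the contraction of $E-Y$.

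A *model* on $K$ is a partition $\mu=(I,J)$ of $K$, and $C^\mu=C/I\setminus J$. It is *normal* if $I$ is independent and $J$ is coindependent. To normalise a model, perform it in any chosen order, always deleting loops and contracting coloops. This changes no intermediate subspace.

**Windows.** A *window* on $Y$ is a pair $(L,U)$ with $L\le U\le F^Y$. Its *order* is $\dim U/L$. A window $(L',U')$ is *inside* it if $L\le L'$ and $U'\le U$. Its *restriction* to $Y'\subseteq Y$ is $(L|Y',U.Y')$, whose order we denote by $\omega(Y')$.

The window of $C$ on $Y$ is $(C|Y,C.Y)$, of order $\lambda(Y)$. Removals outside $Y$ that preserve $\lambda(Y)$ preserve this window, and hence the orders of all subsets of $Y$.

Every window of order $d$ is the window of a subspace, namely the graph of a surjection $U\to F^S$ with kernel $L$, where $|S|=d$. So the facts above apply to $\omega$.

**Lemma 4 (transport).** Let $\mu$ be a model on part of $Y$ such that $(L^\mu,U^\mu)$ has the same order as $(L,U)$. For $X$ disjoint from $Y$, the map $D\mapsto D^\mu$ is injective on the subspaces $D\le F^{X\cup Y}$ whose window on $Y$ is inside $(L,U)$. Distinct windows inside $(L,U)$ stay distinct under $\mu$ and keep their orders.

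*Proof.* Let $U_0$ and $L_0$ consist of the vectors of $U$ and $L$ vanishing on the deleted elements. The map $U_0/L_0\to U/L$ is injective, and $U_0/L_0\to U^\mu/L^\mu$ is surjective. By dimension, both are isomorphisms. They identify $D/L$ with $D^\mu/L^\mu$. ∎

Let $w(Y)$ be the number of windows on $Y$ of representations of $M$, up to scaling. Thus $w(E)=\nu(M)$, and $w$ is increasing. A window of order $d$ has at most $\gamma(d)=q^{2d^2}$ windows inside it. Taking direct sums of windows gives, for disjoint $X_1,X_2$,
$$w(X_1\cup X_2)\le\gamma\big(\lambda(X_1)+\lambda(X_2)\big)\,w(X_1)\,w(X_2).\tag{2}$$

## 3. Exposing a difference

**Lemma 5.** Let $C,C'$ represent $M$, and let $(X,A,Z)$ partition $E$. Put $d=\lambda(X)$ and assume:

1. $\lambda(X\cup K)>d$ for every nonempty $K\subseteq A$;
2. every $K\subseteq A$ with $\lambda(K)\le1$ is a series or parallel set.

Call a model on $A$ *linking* if it preserves $\lambda(X)$. Suppose that $C^\mu$ and $C'^\mu$ have the same window on $Z$ for every linking model $\mu$. Then, after rescaling $C'$ on $A$, the windows of $C$ and $C'$ on $Y=A\cup Z$ are equal.

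*Proof.* We use induction on $|A|$, the case $A=\emptyset$ being trivial. If $A$ contains a parallel pair, delete one member, apply induction, and rescale the deleted element. Series pairs are dual. So assume
$$\lambda(K)\ge2\quad\text{for all }K\subseteq A\text{ with }|K|\ge2.\tag{3}$$

**Step 1: choosing a removal.** Take $e\in A$. One of $M\setminus e$ and $M/e$ has no set $K\subseteq A-e$ of order at most 1 and size at least 3. Indeed, suppose $K_1$ and $K_2$ are such sets in the two minors. Bixby–Coullard and (3) give $|K_1\cap K_2|\le1$. Applied to $K_1$ and the complement of $K_2$, Bixby–Coullard gives $\lambda(K_1-K_2)+\lambda(K_2-K_1)\le3$, contradicting (3).

If $e\in\mathrm{cl}(Z)$, we delete $e$. Otherwise, if $e\in\mathrm{cl}^*(Z)$, we contract $e$. In these cases no subset of $X\cup A-e$ changes order. In the remaining case we use the removal just found. By duality, assume we delete.

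**Step 2: agreement without $e$.** In $M\setminus e$, every set between $X$ and $X\cup A-e$ has order at least $d$. Let $X_1$ be a maximal one of order $d$, and put $A_1=A-e-X_1$. By Tutte's theorem, a linking model on $A_1$ in $M\setminus e$ extends to a linking model on $A$ giving the same windows on $Z$. By induction, after rescaling $A_1$, the subspaces $C\setminus e$ and $C'\setminus e$ have a common window on $A_1\cup Z$.

Suppose $X_1\ne X$. Then $e\notin\mathrm{cl}^*(Z)$, so $\lambda_{M\setminus e}(Z)=\lambda_M(Z)>d$, and therefore $A_1\ne\emptyset$. By condition 1, $\kappa_M(X_1\cup e,Z)=\lambda_M(X_1\cup e)=d+1$. Choose a model $\mu$ on $A_1$ preserving this order.

Induction applies to $M^\mu$. So, after rescaling, $C^\mu\setminus e$ and $C'^\mu\setminus e$ have the same window on $(X_1-X)\cup Z$. The model $\mu$ preserves the order $d$ of the common window on $A_1\cup Z$, so Lemma 4 lets us undo it.

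Thus, whether or not $X_1=X$, we may assume that $C\setminus e$ and $C'\setminus e$ have a common window $(L_0,U_0)$ on $Y-e$, of order $d$.

**Step 3: the position of $e$.** Since $\lambda(X\cup e)=d+1$, the window of $C$ on $Y$ arises by adjoining a single vector $(x,1)$ to both $L_0$ and $U_0$. Let $(x',1)$ be the corresponding vector for $C'$. Neither $x$ nor $x'$ lies in $U_0$. If they are proportional modulo $L_0$, rescaling $e$ finishes the proof. Suppose they are not.

Realise $(L_0,U_0)$ as a subspace on $(Y-e)\cup S$, with $|S|=d$. Adjoin $x$ and $x'$, with entry 1 in new coordinates $e$ and $e'$ respectively. Call the result $D$, and put $T=Z\cup S$. In $D$ we have $\lambda(\{e,e'\})=2$, so (3) gives $\kappa(\{e,e'\},T)=2$.

Call a subspace of $F^T$ *good* if it projects onto $F^S$ and has no nonzero vector supported on $S$. Equivalently, its window on $Z$ has order $d$. Choose a model $\mu$ on $A-e$ preserving $\lambda(X\cup e)=d+1$. Then
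$$B_0=D^\mu\setminus\{e,e'\}\ <\ B_1=D^\mu/e\setminus e'$$
are both good, and $\dim B_1/B_0=1$.

Perform individual removals of $\mu$ as long as one can do so while keeping $\kappa(\{e,e'\},T)=2$. Each remaining element outside $T$ then lies in a set of order 2 that contains $\{e,e'\}$ and avoids $T$. Such sets are closed under union. So the window $(P,Q)$ on $T$ now has order 2, and $P\le B_0<B_1\le Q$.

By Tutte's theorem, complete these removals to a model $\sigma$ on $A-e$ preserving that order. Then $V=D^\sigma/e\setminus e'$ and $V'=D^\sigma/e'\setminus e$ satisfy $V\cap V'=P$ and $V+V'=Q$. There are two cases.

- *$P=B_0$.* Here $P$ projects onto $F^S$, so $V|Z\ne V'|Z$. The vectors of $Q$ supported on $S$ form a space of dimension at most one, meeting $P$ trivially. So $V$ or $V'$ is good.
- *$Q=B_1$.* Here projection to $Z$ is injective on $Q$, so $V.Z\ne V'.Z$. The projection of $P$ to $F^S$ has codimension at most one, and that of $Q$ is onto. So $V$ or $V'$ is good.

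Goodness of either subspace says that $\sigma$, followed by contraction of $e$, is a linking model of $M$. It gives $C$ and $C'$ different windows on $Z$, a contradiction. ∎

## 4. Representations seen from a grid

Let $Z$ be the edge set of an oriented $n\times n$ grid whose top row has vertices $1,\dots,n$. A subspace of $F^Z$ is *flat* if it contains the signed cycle of every square face and is orthogonal to the signed star of every vertex outside the top row.

**Lemma 6.** There is $m_0$, independent of $n$, such that any matroid on $Z$ is represented by at most $m_0$ flat subspaces.

*Proof.* Let $\mathcal C$ be the set of these subspaces. For $C\in\mathcal C$, the edges, viewed in $F^Z/C$, are differences of points $u_v$ assigned to the vertices. The affine dependencies among $u_1,\dots,u_n$ determine $C$.

Call $u_b-u_a$ the *chord* $ab$. The rank of a non-crossing family of chords (shared ends are allowed) is the same for all $C$. Indeed, its components form a non-crossing partition of the top row. The blocks can be joined by disjoint trees in the grid, and the matroid restricted to these trees determines that rank.

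Choose a maximal independent set $\{e_j=u_{j+1}-u_j:j\in J\}$ of top edges. In the product ring $R=F^{\mathcal C}$, let $s_j(v)$ record the $e_j$-coordinate of $u_v-u_j$ in every representation. Adding top edges to a family of chords shows:

> (∗) For $J_0\subseteq J$ and non-crossing chords $ab$, the matrix $(s_j(b)-s_j(a))_{ab,\;j\in J_0}$ has the same rank in every coordinate of $R$.

In particular, each $s_j(b)-s_j(a)$ is zero or a unit, so each $s_j$ takes at most $q$ values. If the $s_j$ take $v$ values altogether, then $|\mathcal C|\le q^v$.

Suppose $|\mathcal C|$ is very large. Then there are many indices $j$, with vertices $z_j$, such that the elements $s_j(z_j)$ are pairwise distinct and not $0$ or $1$. Call the sequences $x_j=j$, $y_j=j+1$ and $z_j$ *tracks*. Fix $C_0\in\mathcal C$ and put $N=p(q-1)$. By Ramsey's theorem we can keep $N+3$ indices so that:

- for each track $\tau$, the $C_0$-coordinate of $s_j(\tau_i)$ depends only on the sign of $i-j$;
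- the triples $(x_j,y_j,z_j)$ have the same internal order, and the pairs $\{x_j,y_j\}$ are disjoint;
- either the triples occupy disjoint intervals, or $z$ is constant or strictly monotone and lies wholly on one side of the other tracks.

Call the first and last indices, and their points, *outer*. The other $N+1$ indices are *inner*. For inner $j$ and a track $\tau$, put
$$a_j=s_j(\tau_j)-s_j(\tau_i)\ \ (i<j),\qquad b_j=s_j(\tau_i)-s_j(\tau_j)\ \ (i>j).$$
By (∗), these do not depend on $i$. An *outer difference* is a sequence $t_j=s_j(v)-s_j(u)$ with $u,v$ outer. Each of these sequences has constant $C_0$-coordinate, and is either zero or a sequence of units.

We show that the nonzero ones are all proportional over $R$. Each test below uses non-crossing chords that are dependent in $C_0$, hence in every coordinate. In tests (b)–(d), $J_0$ is any set of $N$ inner indices, renumbered $1,\dots,N$. The chord $\tau_i\tau_{i+1}$ is then $b_ie_i+a_{i+1}e_{i+1}$.

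(a) Two outer chords with a common end, tested on two inner indices, give proportional outer differences. So all outer differences are multiples of one of them, say $t$.

(b) Suppose a track has $a$, $b$ and $a+b$ nonzero. Use its chords $\tau_i\tau_{i+1}$ and the chord joining its outer points, which is $\sum(a_i+b_i)e_i$. They are dependent exactly when $\prod(-b_i/a_i)=1$. This holds in $C_0$, since $q-1$ divides $N$. Comparing sets $J_0$ that differ in one index shows that $b_j/a_j$ is constant. So $a$ is proportional to the outer difference $a+b$.

(c) Suppose a track has $a=-b\ne0$, and $t\neq0$. Use the chords $\tau_i\tau_{i+1}$ and the outer chord defining $t$. Dependence means $\sum t_i/a_i=0$, which holds in $C_0$ since $p$ divides $N$. So $t_j/a_j$ is constant.

(d) Suppose $t=0$, and tracks $\tau,\tau'$ have nonzero sequences $a,a'$. If the tracks occupy disjoint intervals, the chords $\tau_i\tau_j$ and $\tau'_i\tau'_j$, tested on $\{i,j\}$, show proportionality. Otherwise, say $\tau_i<\tau_i'<\tau_{i+1}$. Use the chords $\tau'_i\tau_{i+1}$ and $\tau_1\tau'_N$. Dependence means $\prod a_i/a'_i=1$, and again the ratio is constant.

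Hence $s_j(z_j)-s_j(x_j)=s_j(z_j)$ is proportional to $s_j(y_j)-s_j(x_j)=1$. So $s_j(z_j)$ is constant, a contradiction. ∎

Now let $Z$ be any subset of a matroid, and fix a normal model $(I,J)$ on $E-Z$. The *profile* of a representation $C$ consists of $C/I\setminus J$ and, for each $f\in I\cup J$, the subspace of $F^Z$ obtained by switching the operation on $f$.

By normality, switching a subset of $J$ gives the sum of the individual switches, and switching a subset of $I$ gives their intersection. So **the profile determines the window on $Z$ after any part of the model has been performed.**

**Lemma 7.** Let $\mathcal C$ be a set of representations of one matroid. If every model on $E-Z$ yields at most $m$ distinct subspaces from $\mathcal C$, then the number of profiles is bounded in terms of $m$.

*Proof.* We may assume that the members of $\mathcal C$ share $B=C/I\setminus J$. By duality it suffices to bound the data for $J$. Switching $f\in J$ adds a subspace $u_f(C)\le F^Z/B$ of dimension at most one. The ranks of sets of these subspaces do not depend on $C$.

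Suppose very many members have distinct tuples $(u_f)_{f\in J}$. Repeatedly choose $f_i$ on which the remaining family is not constant, keep its largest class, and choose $C_i$ outside that class. We obtain a long sequence in which all $C_j$ with $j>i$ give $u_{f_i}$ a common value $v_i\ne u_{f_i}(C_i)$.

By construction, no two $f_i$ give the same point. So we may keep $3m+3$ indices whose points are independent. For each $i$, either $v_i$ lies outside the span of the points $u_{f_l}(C_i)$, or its expansion in them involves some index $\sigma(i)\ne i$. The graph with edges $i\sigma(i)$ is 3-colourable, so it has a stable set of size $m+1$. Switching the corresponding $f_i$ yields $m+1$ distinct subspaces, a contradiction. ∎

## 5. Small minors

In this section each minor of $M$ comes with a model. For a set $W$ of representations of $M$, write $N\le_W N'$ if some model takes $N'$ to $N$ and respects, up to scaling, the representations induced by each member of $W$. Let $w^W_N$ count only the windows induced by $W$. If $N\le_WN'$, then
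$$w^W_N(Y\cap E(N))\le\gamma(\lambda_{N'}(Y))\,w^W_{N'}(Y).\tag{4}$$

The next three lemmas adapt familiar arguments so that they respect representations: bounded bridging [5], shortening paths by pivots, and the splitter argument [10].

**Lemma 8.** Let $N$ be a minor of the $F$-representable matroid $M$. There is a minor $N'$, of size bounded in terms of $|E(N)|$ and $|W|$, such that $N\le_WN'$ and $\kappa_{N'}(S,T)=\kappa_M(S,T)$ for all disjoint $S,T\subseteq E(N)$. If $M$ is 3-connected, and $N$ has at least four elements and no loops or coloops, then $N'$ can be chosen 3-connected.

*Proof.* Assume $W\neq\emptyset$. It suffices to treat one pair $(S,T)$ at a time, enlarging $N$ each time. Take $N'$ minimal, and call a set *tight* if it attains $\kappa(S,T)$ in $N'$. Tight sets form a lattice. For each $e\notin E(N)$, minimality gives two tight sets differing only in $e$. Hence a maximal chain of tight sets adds each such element on its own. List them in this order as $e_1,\dots,e_n$, and let $T_i$ be the tight set reached on adding $e_i$.

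Let $\mu$ be the model giving $N$, and let $\sigma$ be a model on the same elements preserving $\kappa(S,T)$. Apply $\mu$ to $e_1,\dots,e_i$ and $\sigma$ to the rest. This gives a $W$-indexed tuple $D_i$ of subspaces of $F^{E(N)}$.

If $n$ is large, then $D_i=D_j$ for some $i<j$. By Lemma 4, applied to the windows on $E(N')-T_j$, the two tuples were already equal before $e_{j+1},\dots,e_n$ were removed. So we can remove $e_{i+1},\dots,e_j$ according to $\sigma$, contradicting minimality.

For the last assertion, take $N'$ of minimum size for all pairs together. A 1- or 2-separation of $N'$ has a side $K$ with $|K\cap E(N)|\le\lambda(K)$, because $M$ is 3-connected. We can reduce $K$ to $\lambda(K)$ elements, using the model of $N$ if $K$ meets $E(N)$. This contradicts minimality. ∎

**Lemma 9.** Let $N$ be a minor of $M$, and let $C,C'$ be inequivalent representations of $M$. They remain inequivalent on some minor $N'$ with at most $9|E(N)|+4$ elements, where $N\le_WN'$ for every $W$. No new element is a loop or coloop of $N'$.

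*Proof.* Take $N'$ minimal, and write the representations in standard form with respect to a basis displaying $N$. We may assume that the matrices for $C$ and $C'$ are equal on $N$. Orient their common bipartite support graph from rows to columns, and label each edge by the ratio of its two entries. Inequivalence means that some cycle is *unbalanced*: its oriented label product is not 1.

Contract each component of the subgraph on $E(N)$ to an *old* vertex, and take a shortest unbalanced cycle $Q$. It is chordless. By minimality, every unbalanced cycle contains all new vertices.

An old vertex on $Q$ has at most two neighbours. Two neighbours of an old vertex off $Q$ give two cycles through it, one of them unbalanced. So these neighbours are consecutive among the new vertices of $Q$. Thus every old vertex has at most three neighbours.

If $|Q|>8|E(N)|+4$, then $Q$ has two consecutive new vertices with no old neighbour. Pivot on their edge and remove both. This replaces a path of length three by an edge with the same label product, and changes no entry on $N$ in any representation. That contradicts minimality. ∎

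**Lemma 10.** Let $M$ be 3-connected with at least four elements.

(a) Let $M_1$ be $M\setminus e$ or $M/e$. If a side $K$ of a 2-separation of $M_1$ is not a series or parallel set, then for some $f\in K$, the set $K-f$ has order 1 in both $M_1\setminus f$ and $M_1/f$.

(b) Let $N$ be a 3-connected minor with at least four elements. There is a sequence of single removals, through nearly 3-connected matroids, from $M$ to a copy of $N$ carrying the same induced representations up to scaling. The copy arises by replacing one element at a time.

*Proof.* (a) Consider the part of the 2-sum containing $K$. An element $f$ fails only if it is in series or in parallel with the basepoint. Both kinds cannot occur in this connected matroid. So if every $f$ fails, $K$ is a series or parallel set.

(b) Suppose a set $K$ of order 1 contains at most one element of $N$. Then $N$ and its representations depend only on the windows on the complement of $K$. So any removal in $K$ that keeps its order retains a copy of $N$, with at most one element replaced.

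Remove series and parallel duplicates in this way whenever they occur. If there are none, let $M_1$ be a single removal that keeps $N$. Use it if $M_1$ is nearly 3-connected. Otherwise (a) gives an element $f$ both of whose removals keep a copy of $N$, and Bixby's lemma applies to $f$. ∎

**Big sets.** Fix $d\geq1$ and put $g=64d^2$. In a large rectangular grid, every separation of order at most $d$ has a side with at most $g$ edges. To see this, call a square face *mixed* if it meets both sides. At most $d$ mixed faces are pairwise vertex-disjoint, so at most $4d$ faces are mixed. The rows and columns of faces containing no mixed face all belong to one side. The other side lies within the remaining $(4d)^2$ faces.

Let $H$ be a large grid. In a matroid with $M(H)$ as a minor, call $Y$ *big* if $\lambda(Y)\le d$ and $Y$ contains more than half of $E(H)$. A big set omits at most $g$ edges of $H$. So the replacements in Lemma 10(b) do not change which sets are big.

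**Lemma 11.** Let $M$ be 3-connected, let $N$ be a 3-connected minor having $M(H)$ as a minor, and let $W$ and $t$ be given. There is $t'$, depending only on $d$, $t$, $|E(N)|$ and $|W|$, with the following property. If $w(Y)\ge t'$ for all big $Y$ in $M$, then there are $W'\supseteq W$ and a 3-connected minor $N'$, both of size at most $t'$, such that $N\le_WN'$ and $w^{W'}_{N'}(Y)\ge t$ for all big $Y$ in $N'$.

*Proof.* We build minors $N=N^0,N^1,\dots,N^{2d+2}=N'$. We enlarge $W$ as we go, and each new minor respects the current $W$.

Given $N^i$, consider in turn each big $Y\subseteq E(N^i)$ with $\kappa_M(Y,E(N^i)-Y)=\lambda_{N^i}(Y)$. Let $\hat Y$ be the smallest set attaining this minimum in $M$. Let $P$ be the minor built so far. Apply its model only outside $\hat Y\cup E(P)$, obtaining $M'$. The order of $\hat Y$ is unchanged, so $M'$ inherits at least $t'$ inequivalent representations.

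Choose $t\gamma(d)q^{4|E(P)|^2}$ of them and add them to $W$. By Lemma 9, enlarge $P$ within $M'$ to a bounded minor $P'$ on which they are pairwise inequivalent. At most $|E(P)|$ elements of $P'$ lie outside $\hat Y$. So at most $q^{4|E(P)|^2}$ subspaces share a given window on $\hat Y\cap E(P')$, and
$$w^W_{P'}(\hat Y\cap E(P'))\ge t\gamma(d).\tag{5}$$
After treating every $Y$, apply Lemma 8 to get $N^{i+1}$. All sizes are bounded independently of $t'$, so a suitable $t'$ exists.

Let $Y$ be big in $N'$, and put $Y^i=Y\cap E(N^i)$. The orders of these sets in their minors are nondecreasing, so $Y^i,Y^{i+1},Y^{i+2}$ have the same order for some $i$. By the choice of $N^{i+2}$, some set $Y^*$ of that order in $M$ meets $E(N^{i+1})$ in $Y^{i+1}$. Thus $Y^i$ was treated, and its set $\hat Y$ lies in $Y^*$. The corresponding set in (5) is therefore contained in $Y$. Now (4) gives the result. ∎

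## 6. The local theorem

**Theorem 12.** There are $d,h,t$ such that every 3-connected $F$-representable matroid with an $h\times h$ grid minor $H$ has a big set $Y$ with $w(Y)\le t$.

*Proof.* Let $m_1$ be the bound in Lemma 7 for $m_0$. Put $m=m_1^2+1$ and $d=2m$. Take $h$ large enough for Steps 2 and 3 below. Suppose every big set has $w(Y)>t$, where $t$ is large in terms of $h$.

Lemmas 8 and 11 give nested 3-connected minors $N_0,N_1,\dots,N_m$, with $M(H)$ a minor of $N_0$, and sets $W_j$ with $N_j\le_{W_j}N_m$, such that
$$w^{W_j}_{N_j}(Y)>\gamma(d)\,\pi_{j-1}\quad\text{for all big }Y\text{ in }N_j.\tag{6}$$
Here $\pi_{j-1}$ bounds the number of profiles on $E(N_{j-1})$. Such a bound exists by Lemma 7, since $F^{E(N_{j-1})}$ has boundedly many subspaces.

By Lemma 10(b), fix a *list* of removals leading from $N_m$ through copies of $N_{m-1},\dots,N_0$, with all intermediate matroids nearly 3-connected. Continue the list down to $M(H)$.

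### Step 1: carrying a window down the list

We maintain a minor $P$, a big set $Y$, and a window on $Y$ of order at most $d$ that has the window of some representation inside it. Thus $\omega\ge\lambda$ on subsets of $Y$. The window is *linked* if $\omega(Y')\ge\omega(Y)$ for all big $Y'\subseteq Y$. It is *closed* if the inequality is strict whenever $Y'\ne Y$. We use two moves.

- *Shrink.* Restrict to a minimal big subset minimising $\omega$. The result is closed. If the window was linked, its order is unchanged, and Tutte's theorem gives an order-preserving model on the part of $Y$ given up. We **record** this model but do not perform it.
- *Remove.* If the window is closed, remove an element of $Y-E(H)$ in either way. The result is linked and has the same order, because one removal lowers $\omega$ by at most one.

To *descend* is to follow the list, skipping elements no longer in $Y$ and shrinking after each removal. By Lemma 4, the removals and recorded models preserve the order of the window of a representation. That is a property of the matroid, so they do so for every representation.

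### Step 2: collecting $m$ differences

Start with $P=N_m$ and $Y=E(N_m)$. We run stages $j=m,\dots,1$. At the start of stage $j$, the list has reached $N_j$ and $Y\subseteq E(N_j)$. The window carried is that of a representation, and is closed of order at most $2(m-j)$.

By (4) and (6), there are representations $C,C'$ whose windows on $Y$ are inequivalent, but whose profiles on $E(N_{j-1})$, for the model given by the list, are equal. If we descended to $N_{j-1}$, their windows would become equal. Descend until the next removal and shrinking would first make the windows equivalent, and stop just before that removal. Say the windows of $C$ and $\delta C'$ would be equal on $Y_1$, where $\delta$ is a scaling. Put
$$C_j=C,\qquad C_j'=\delta C',\qquad S_j=E(P)-Y.$$

In $P$, the smallest window on $Y_1$ having the windows of both $C_j$ and $C_j'$ inside it has order at most $\lambda(Y)+2$. Restrict it to a closed window on a big set $Y_2\subseteq Y_1$, recording nothing yet.

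Apply Lemma 5 to the partition $(S_j,Y-Y_2,Y_2)$. Condition 1 holds by closedness on $Y$. For condition 2, the set $Y$ lies in a nearly 3-connected minor of $P$ from the list, and a subset of $Y-Y_2$ of order 1 has the same windows in both matroids. We obtain a linking model on $Y-Y_2$ that gives $C_j$ and $C_j'$ different windows on $Y_2$. Record it. Replace $Y$ by $Y_2$, and descend to $N_{j-1}$ carrying the new window.

We claim that $C_j$ and $C_j'$ now have the same window on $Y$. The windows of $C$ and $C'$ are equal, by their profiles, so it suffices to show that $\delta$ is constant on $Y$.

Let $(L,U)$ be the window carried. Then $\delta L\le\delta(C.Y)=\delta(C'.Y)\le U$. Let $Y_\alpha$ be the part of $Y$ where $\delta=\alpha$. Multiplication by $\delta-\alpha$ embeds $L.(Y-Y_\alpha)$ in $U|(Y-Y_\alpha)$. Hence
$$\omega(Y_\alpha)=\omega(Y)-\dim U|(Y-Y_\alpha)+\dim L.(Y-Y_\alpha)\le\omega(Y).$$
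Some $Y_\alpha$ has more than $g$ edges of $H$ and is therefore big. Closedness gives $Y_\alpha=Y$, proving the claim.

The common window of $C_j$ and $C_j'$ is linked, by Tutte's theorem and Lemma 4. Shrink it, and the stage is complete. After the last stage, descend to $H$, ending with $Y=Y_0\subseteq E(H)$.

For a representation $C$, let $\Omega_j(C)$ be its window on the current $Y$ after the recorded operations outside $S_j$ have been performed. Then
$$\Omega_j(C_j)\ne\Omega_j(C_j'),\qquad \Omega_j(C_i)=\Omega_j(C_i')\quad(i>j).\tag{7}$$
The equality holds because earlier pairs had equal windows outside $S_j$. The inequality held when created. It persists by Lemma 4, since each later operation preserves the order of a window that has both sides inside it.

### Step 3: making the grid flat

Put $s=4d+1$, and take $n$ large in terms of $d$. Form a graph $\Gamma$ from the $2n\times sn$ grid by cutting its lower half into $s$ disjoint $n\times n$ *tabs*, that is, by deleting the edges between them. Each tab meets the rest of $\Gamma$ only in its top row.

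The graph $\Gamma$ is covered by its upper half and $s$ vertical rectangles, each overlapping the upper half in an $n\times n$ grid. So every separation of $\Gamma$ of order at most $d$ has a side with at most $(s+1)g$ edges, which is fewer than a tab has.

Write $\mathcal Z(G)$ for the cycle space of a graph $G$, and put $H_0=H/(E(H)-Y_0)$. Graphic matroids are uniquely representable. We may therefore rescale each pair $C_j,C_j'$ together so that its common window on $Y_0$ satisfies $L_j\le\mathcal Z(H_0)\le U_j$. Put $L=\bigcap L_j$ and $U=\sum U_j$, so that $\dim U/L\le md$.

*Claim. There is a normal model taking $H_0$ to $\Gamma$ that takes both $L$ and $U$ to $\mathcal Z(\Gamma)$.*

Work in a large interior subgrid untouched by $E(H)-Y_0$. The signed cut of a vertex set defines a functional on $U/\mathcal Z(H_0)$. It is additive in the set and takes at most $q^{md}$ values. Colour $(a,b)$ by its value on the initial $a\times b$ rectangle. The bipartite Ramsey theorem gives a large monochromatic product set, hence a large array of adjacent rectangles whose cuts annihilate $U$. The remaining vertices induce a connected graph whose cut also annihilates $U$. Contract a spanning tree of each of these sets. Now $U$ is the cycle space, and the graph still contains a large grid.

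Apply the same argument to rectangles of faces in that grid, taking their boundary cycles modulo $L$. This gives a subdivided large grid, hence a subdivision of $\Gamma$, all of whose cycles lie in $L$. Attach the remaining vertices by a forest and delete all other edges. Contract the forest and suppress the subdividing vertices. This proves the claim.

Descend along this model, now defining big sets by $\Gamma$. Sets that are big for $\Gamma$ were big for $H$, so the starting window is closed. We end with a big set $Y\subseteq E(\Gamma)$. Let $G$ be the minor of $H_0$ produced by the removals actually performed. Then $\Gamma=G/I\setminus J$ with $(I,J)$ normal.

Every $C_j$ and $C_j'$ now has the same window on $Y$ as $\mathcal Z(G)$. Indeed, a vector of $\mathcal Z(G)$ supported on $Y$ lies in $\mathcal Z(\Gamma)$. By the claim, it lifts to a vector in the image of $L$ that vanishes on $J$. The difference is a cycle vector supported on the forest $I$, hence zero. The argument for $U$ is dual. This window has order at most $d$.

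Discard tabs in three steps.

- *Tabs not contained in $Y$.* Each has a mixed face, so there are at most $d$.
- *Remaining tabs with a face that is not a cycle of $G$.* Choose one such face in each. They are vertex-disjoint, so they are independent modulo $\mathcal Z(G)|Y$. There are at most $d$.
- *Remaining tabs with a vertex, outside the top row, whose star is not orthogonal to $\mathcal Z(G).Y$.* Choose one such vertex $v$ in each. Each is incident in $G/I$ with a non-loop edge of $J$. A combination $\sum a_v\,\mathrm{star}(v)$ is orthogonal to $\mathcal Z(G).Y$ only if $a$, extended by zero, agrees at the ends of these edges. These equations have rank at least half the number of chosen vertices. Their rank is at most $d$, since the stars annihilate $\mathcal Z(\Gamma).Y$. So there are at most $2d$ such tabs.

Some tab remains. Let $Z$ be its edge set. Every minor on $Z$ of every $C_j$ and $C_j'$ is flat.

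### Step 4: the contradiction

Every set of order at most $d$ containing $Z$ is big. So Tutte's theorem gives an order-preserving model on $Y-Z$. Record it, so that (7) holds on $Z$.

The recorded operations form a model on $E(P)-Z$. Normalise it in reverse order of recording. This changes no $\Omega_j$, and the profile of a representation now determines all its windows $\Omega_j$. By (7), the $m$ pairs $(C_j,C_j')$ have distinct ordered pairs of profiles. By Lemmas 6 and 7 there are at most $m_1^2<m$ such pairs. ∎

## 7. Proofs of Theorem 1 and Corollary 2

A *tangle of order $\theta$* chooses a *small* side of every separation of order less than $\theta$, so that no three small sets cover $E$ and no complement of a singleton is small. Geelen, Gerards and Whittle [2] proved that, in an $F$-representable matroid, every tangle of sufficiently large order dominates a grid minor of prescribed size. So there is $\theta>d$ such that every tangle of order $\theta$ has an $h\times h$ grid minor for which the complements of big sets are small. Take $\theta\ge q$ and put $k=6\theta$.

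Let $M$ be 3-connected and $F$-representable. Let $\lambda(X)\le k$ and $|X|\ge2$. We claim that, for a constant $c$, one of the following holds.

1. $X$ has a partition into nonempty sets $X_1,X_2$ of order at most $k$, and $w(X)\le c\,w(X_1)w(X_2)$.
2. $X$ has a proper subset $X_1$ of order at most $k$, and $w(X)\le c\,w(X_1)$.

If such a partition exists, use (2). Otherwise $\lambda(X)=k$. For each separation $(A,B)$ of order less than $\theta$, one of $A\cap X$ and $B\cap X$ then has order at least $k$. By (1), the other has order less than $k/3$. Declare the corresponding side small. Three small sets cannot cover $X$, and $\lambda(X-e)\ge k$ for every $e$, so this is a tangle.

Theorem 12 gives a set $Y$ of order at most $d$, with small complement and $w(Y)\le t$. By (2), the second alternative holds with $X_1=X-Y$.

Apply the claim recursively from $E$, omitting empty sets. This gives a rooted tree of distinct sets forming a laminar family. Let $T(X)$ count the nodes of the subtree rooted at $X$. Singletons have $w=1$, so $\nu(M)\le c^{T(E)}$. Also
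$$T(X)+1\le2|X|,\qquad T(X)-T(X')\le2|X-X'|\quad\text{for }X'\text{ below }X.$$

Along some root-to-leaf path, $T+1$ drops by a factor of at most 2 at each step. If $T(E)\ge4^\ell b$, choose $X_i$ on this path with $4^ib\le T(X_i)+1<2\cdot4^ib$, for $1\le i\le\ell$. These sets form an $(\ell,b)$-chain of order $k$. This proves Theorem 1. ∎

The same tree, combined with decomposition into 1- and 2-sums, shows that every matroid satisfies
$$\nu(M)\le 2^{O(|E(M)|)}.\tag{8}$$

For Corollary 2, simplify a vertically $(k+2)$-connected representable matroid. The result is 3-connected. Each separation of order at most $k$ has a side of rank at most $k$, hence with at most $q^k$ elements. So chains of order $k$ have bounded length.

For the second assertion we use the theorem of Ben-David and Geelen [1]: for every $j$, chains of order $j$ in excluded minors for $F$-representability have bounded length. A chain of order $k$ after $s$ removals gives a chain of order $k+s$ before them. ∎

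## 8. Proof of Theorem 3

A collection of rank values *pins* $M$ if every $F$-representable matroid having those values equals $M$. It suffices to pin an excluded minor with at most $n$ elements. Rank values of a minor are differences of rank values of the original matroid. Any wrong candidate representation can be refuted by one value. Put $a=4k+1$.

### Pinning from minors

The *freedom* of $e$ is the largest size of an independent set of clones containing $e$ in an extension of $M$. Call deletion of $e$ *tame* if its freedom is at most $a$, and define tame contraction dually. We use three facts from [7, Section 3 and the proof of Theorem 4.1], valid for $F$-representable matroids and excluded minors.

- At least one of the two removals of $e$ is tame.
- If a removal of $e$ lowers the order of both $X$ and $X\cup e$, where these orders are at most $a$, then the opposite removal is tame.
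- If a tame removal $M'$ of $M$ is pinned, then $O(n)\,\nu(M')$ further values pin $M$.

With Bixby's lemma, the first two facts show that every element of a 3-connected such matroid has a tame removal that is nearly 3-connected.

By (8), a representable matroid on $O(\log n)$ elements is pinned by polynomially many values: add one element at a time and refute all wrong extensions.

Suppose next that $M'$ arises from a representable $M$ by removals inside a set $X$ of size $O(\log n)$, preserving $\lambda(X)\le a$. Let $M_X$ be a minor in which $E-X$ is reduced to $\lambda(X)$ elements, with its order preserved. Pin $M'$ and $M_X$, and reveal $\lambda(X)$. As in (2), at most $\gamma(2a)\nu(M')\nu(M_X)$ candidates remain. Call this a *short step*.

It therefore suffices to reach a matroid on $O(\log n)$ elements by tame removals and short steps, through matroids with polynomially many representations.

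### Solid sets

Call $X$ *solid* if it is not the union of two sets of smaller order. This is a variant of the titanic sets of Robertson and Seymour [12]. Sets of order at most 1 are solid. A set of order $j$ is a union of at most $2^j$ solid sets of order at most $j$.

Call $A\subseteq X$ *full* if $\kappa(A,E-X)=\lambda(X)$. Then $X$ is solid exactly when every cover of $X$ by two subsets has a full member.

**Lemma 13.** There is $r$ such that, in an $F$-representable matroid, every solid set $X$ of order at most $a$ can be reduced, by removals inside it, to a solid set of the same order with at most $r$ elements. If $|X|>r$, some single tame removal in $X$ leaves it solid of the same order.

*Proof.* Start with the pair $(\emptyset,\emptyset)$. Given a pair $(A,B)$ with neither member full, take the maximal sets attaining $\kappa(A,E-X)$ and $\kappa(B,E-X)$. Mark an element $z\in X$ outside both, and continue with $(A\cup z,B)$ and $(A,B\cup z)$. Each step raises one of the two connectivities, so at most $4^a$ elements are marked. Every partition of the marked set into two parts has a full part.

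Temporarily reduce $E-X$ to $\lambda(X)$ elements and apply Lemma 8. This reduces $X$ to bounded size while preserving $\kappa(A,E-X)$ for all marked sets $A$, so $X$ stays solid.

Consider the first removal. If the opposite removal also preserves these connectivities, choose a tame one of the two. Otherwise the given removal is tame. ∎

When a solid set $X$ is reduced to a solid set $X'$ of the same order, define a map from subsets of the new matroid to subsets of the old:
$$\varphi(Y)=\begin{cases}Y-X&\text{if }X'-Y\text{ is full},\\ Y\cup X&\text{otherwise}.\end{cases}$$
In the second case $X'\cap Y$ is full. Symmetry and submodularity therefore give $\lambda(\varphi(Y))\le\lambda(Y)$. The map preserves inclusion and disjointness. If $|X'|=\lambda(X')\le1$, then $Y\subseteq\varphi(Y)$.

Call a set *cheap* if its order is at most $2k$. We use two operations between large 3-connected representable matroids.

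**Advance.** Choose a minimal solid set $X$ with $\lambda(X)\le a$ and $|X|>r$. One exists because $E$ is solid. Let $M_1$ be the tame removal of an element $e$ given by Lemma 13.

For cheap $Y$, inequality (1) shows that $Y-\varphi(Y)$ has order at most $4k$ in $M_1$, hence at most $a$ in $M$. It is a proper subset of $X$, so minimality gives $|Y-\varphi(Y)|\le2^ar$. In particular, each 2-separation of $M_1$ has a side with at most $2^ar+1$ elements.

If $M_1$ is nearly 3-connected, use it. Otherwise take such a side $K$ that is not a series or parallel set, and take $f\in K$ as in Lemma 10(a). Use instead a tame, nearly 3-connected removal of $f$ from $M$. Map its subsets back by dropping $e$ and applying the maps for $K$ and $X$.

In either case, finish by removing series and parallel duplicates, which is tame and does not change $\nu$. The resulting map satisfies $|Y-\varphi(Y)|\le r_1$ for cheap $Y$, with $r_1$ constant.

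**Repair a solid set $X$ of size $O(\log n)$.** Reduce $X$ to at most $r$ elements. By $\varphi$, each separation of order $j\le1$ now has a side with at most $j$ elements outside $X$. Delete the components lying inside $X$. Then reduce such sides of 2-separations to single elements, keeping the element outside $X$ if there is one. At most $r$ short steps restore 3-connectivity, and $Y-X\subseteq\varphi(Y)$ throughout.

### Scheduling the operations

Begin with a tame, nearly 3-connected removal from the excluded minor, and remove duplicates. By [1], the resulting 3-connected matroid $M_0$ has no $(\ell_0,1)$-chain of order $k$, for a constant $\ell_0$.

Give each element *level* 0. We maintain $\sum_e2^{\mathrm{level}(e)}\le n$. Put
$$s=2^{2k+1}r,\qquad L=(s+r)(1+\lfloor\log_2n\rfloor),\qquad B=2L+r_1.$$
A cheap set is *crowded at level $i$* if it has at most $B$ elements, at least $s$ of them at level $i$.

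If crowded sets exist, choose one with $i$ as large as possible. It contains a cheap solid set $X$ with at least $2r$ elements of level $i$. Repair $X$ and assign level $i+1$ to its survivors. This does not increase the sum. If no set is crowded, advance. In that situation every cheap set has size at most $L$ or more than $B$. Stop when at most $2B$ elements remain.

*Claim. No 3-connected matroid reached has an $(\ell_0,B+1)$-chain of order $k$.*

Divide the process into phases: first the initial repairs, and then each advance with the repairs following it. Within a phase, call a cheap set *light* if its image in the starting matroid of the phase has at most $L$ elements. We show by induction that a light set has

- at most $L+r_1$ elements whose level has not been reassigned in this phase, and
- at most $s+r$ reassigned elements at each level.

In particular, it has at most $B$ elements. This holds before the first repair. Suppose $Y$ is light after a repair at level $i$. Its image before that repair is light, so has size at most $B$. By the choice of $i$, the image has fewer than $s$ elements of level $i+1$. The set $Y$ consists of elements of that image outside $X$, together with at most $r$ survivors of level $i+1$. This completes the induction.

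Each difference $X_j-X_{j-1}$ in an $(\ell_0,B+1)$-chain of order $k$ is cheap and not light. Since the maps preserve inclusion and disjointness, the chain maps to an $(\ell_0,L+1)$-chain of order $k$ at the start of the phase. In the first phase this is impossible. At the start of any later phase no set is crowded, so the image is an $(\ell_0,B+1)$-chain. Induction on the phases proves the claim.

By Theorem 1, every 3-connected matroid reached has at most $c^{4^{\ell_0}(B+1)}=n^{O(1)}$ inequivalent representations. By (2) and (8), the intermediate matroids also have polynomially many. There are at most $n$ steps. Pinning the last matroid and working backwards pins the excluded minor with $n^{O(1)}$ rank values. ∎
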